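# Coarse separation in amenable groups, Lie groups and Kazhdan groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no finitely generated amenable group of exponential growth is coarsely separated by a family of subsets of subexponential growth. More precisely, the growth exponent of a separating family is at least one tenth of that of the group. We also determine exactly which connected Lie groups have a separating family of subexponential growth. These results answer two questions of Bensaid, Genevois and Tessera. For groups of exponential growth satisfying a law, and for infinite groups with property (T), we obtain exponential lower bounds at all large radii.

## 1. Introduction

Let $X$ be a Cayley graph, or a connected Lie group with a left-invariant Riemannian metric. Write $S^{+L}$ for the closed $L$-neighbourhood of $S\subset X$. Following [BGT1], a family $\mathcal S$ of subsets *coarsely separates* $X$ if there is $L\ge0$ with the following property: for every $D$ there is $S\in\mathcal S$ such that two components of $X\setminus S^{+L}$ contain points at distance at least $D$ from $S$. The growth of the family is
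$$V_{\mathcal S}(r)=\sup\{|S\cap B(s,r)| : s\in S\in\mathcal S\}.$$
In a Lie group, $|\cdot|$ means the number of unit balls needed to cover the set.

Put $\omega(F)=\limsup_{r\to\infty}\frac1r\log F(r)$. As in [BGT2, BGT3], write $X\in\mathfrak M_{\exp}$ if $\omega(V_{\mathcal S})>0$ for every coarsely separating family. Write $X\in\mathfrak M^+_{\exp}$ if this holds with $\liminf$ in place of $\limsup$. This stronger condition is the one formulated in [BGT1, §2]. Both classes are invariant under quasi-isometry.

### Previous results

Bensaid, Genevois and Tessera [BGT1, Theorems 1.3 and 1.4] proved exponential lower bounds for:

- symmetric spaces of non-compact type other than $\mathbb H^2_{\mathbb R}$;
- thick higher-rank Euclidean buildings with cocompact affine Weyl group, and Bourdon's buildings;
- horocyclic products of regular trees and rank one symmetric spaces.

The last item includes the lamplighter groups over $\mathbb Z$, the groups $BS(1,n)$ with $n\geq2$, and SOL. For groups with growth $\asymp r^d$ they proved $V_{\mathcal S}(r)\gtrsim r^{d-1}$ [BGT1, §3.2].

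In [BGT1, §7.3] they asked whether all finitely generated amenable groups of exponential growth lie in $\mathfrak M_{\exp}$. They conjectured this for elementary amenable groups and proposed polycyclic groups as a first case. They also asked which connected Lie groups lie in $\mathfrak M_{\exp}$.

In 2026 they settled the separation problem for hyperbolic groups [BGT2] and right-angled Artin groups [BGT3]. Towards the two questions above, they treated unimodular groups $\mathbb R^d\rtimes\mathbb R^k$ of exponential growth with positive diagonal action [BGT3, Proposition 7.7]. To my knowledge both questions have remained open, the first even for polycyclic groups.

### New results

For a finitely generated group $G$, let $B(r)$ be the ball of radius $r$ about $1$ and put $\beta(r)=|B(r)|$. For a subgroup $N$, not necessarily finitely generated, put $\beta_N(r)=|N\cap B(r)|$.

**Theorem A.** *Let $\mathcal S$ coarsely separate a finitely generated group $G$.*

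1. *For every amenable normal subgroup $N$ of $G$,*
$$\omega(V_{\mathcal S})\ge\tfrac1{10}\,\omega(\beta_N).$$
*In particular, every finitely generated amenable group of exponential growth lies in $\mathfrak M_{\exp}$.*
2. *If $G$ is amenable and not virtually cyclic, then*
$$\limsup_{r\to\infty}\frac{\log V_{\mathcal S}(r)}{\log\beta(r)}\ge\frac1{10}.$$

Part 2 also covers groups of intermediate growth. A line in $\mathbb Z^2$ shows that its constant cannot exceed $1/2$.

**Theorem B.** *Let $\mathcal S$ coarsely separate a finitely generated group $G$, and let $N$ be a normal subgroup satisfying a non-trivial law. There is $C$ such that*
$$\beta_N(r)\le C r^3\,V_{\mathcal S}(Cr)^3\qquad\text{for all } r\ge1.$$
*In particular, every finitely generated group of exponential growth that satisfies a law lies in $\mathfrak M^+_{\exp}$.*

This applies to all virtually solvable groups of exponential growth, and to non-cyclic free Burnside groups of large odd exponent.

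For a connected Lie group $G$ with maximal compact subgroup $K$, put
$$e(G)=\dim G/K-\operatorname{conedim}G,$$
where $\operatorname{conedim}G$ is the covering dimension of the asymptotic cones. If $G$ is real triangulable, $e(G)$ is the dimension of its exponential radical.

**Theorem C.** *Let $G$ be a non-compact connected Lie group. If $e(G)\ge2$, then $G\in\mathfrak M^+_{\exp}$. If $e(G)\le1$, then $G$ is coarsely separated by a single subset of polynomial growth.*

For a symmetric space $X$ of non-compact type, this invariant is $\dim X-\operatorname{rank}X$, which equals $1$ only for $\mathbb H^2_{\mathbb R}$. So Theorem C recovers the lower bound of [BGT1] for symmetric spaces.

**Theorem D.** *Every infinite finitely generated group with property (T) lies in $\mathfrak M^+_{\exp}$.*

I do not know whether every amenable group of exponential growth lies in the stronger class $\mathfrak M^+_{\exp}$.

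The wreath product results [BGT1, Corollary 1.8 and Theorem 6.33] apply to finitely presented groups of exponential growth that have no separating family of subexponential growth. They therefore give the following.

**Corollary.** *Let $G_1,G_2$ be finitely presented groups of exponential growth, each of which is amenable or has property (T). Let $A_1,A_2$ be finitely generated groups of subexponential growth.*

1. *For every finitely generated group $H$, every coarse embedding $G_1\to A_1\wr H$ has image in a bounded neighbourhood of a coset of $H$.*
2. *If $A_1\wr G_1$ and $A_2\wr G_2$ are quasi-isometric, then so are $G_1$ and $G_2$.*

### Method

The main new tool is the notion of a *straight word* (§3). Each letter is a step across a translate of the separator, and in a straight word these crossings are never undone. If the separator is small, few straight words can represent the same group element. On the other hand, few words need to be forbidden to ensure straightness, so many straight words stay inside one Følner set. The two counts contradict each other.

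The induction used for the second count is the counting method of Kolpakov [Ko] and Rosenfeld [Ro]. Pattern-avoiding paths are also used to prove non-amenability in [Bu]. The majority argument in Lemma 2 adapts the persistent families of [BGT1].

## 2. From separators to configurations

In §§2–5 and §7, $G$ has a finite symmetric generating set $\Sigma$, and edges join $x$ to $xs$ for $s\in\Sigma$. Fix a family $\mathcal S$ that coarsely separates $G$ with constant $L$, and put
$$v(t)=\beta(L+1)\,V_{\mathcal S}(t+2L+2).$$
This function is non-decreasing and at least $1$, and $\omega(v)=\omega(V_{\mathcal S})$. For $f:G\to\{0,1\}$, let
$$\partial f=\{x: f(xs)\ne f(x)\text{ for some }s\in\Sigma\}.$$

**Lemma 1.** *For every $D$ there is $f:G\to\{0,1\}$ that equals $0$ on some ball of radius $D$, equals $1$ on another, and satisfies*
$$|\partial f\cap xB(t)|\le\min\{v(t+d(x,\partial f)),\ v(2t)\}\qquad(x\in G,\ t\ge0).\tag{1}$$

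*Proof.* Choose $S\in\mathcal S$ for the depth $D+L+1$, and let $f$ be the indicator function of one of the two components. The balls of radius $D$ about the two deep points are as required.

We have $\partial f\subset S^{+(L+1)}$. Let $x\in\partial f$, and choose $s_0\in S$ within distance $L+1$ of $x$. Every point of $\partial f\cap xB(t)$ lies within $L+1$ of $S\cap s_0B(t+2L+2)$. Hence $|\partial f\cap xB(t)|\le v(t)$. For general $x$, recentre at a nearest point of $\partial f$, and note that the intersection is empty if $d(x,\partial f)>t$. ∎

For all $x,g\in G$ we also have
$$\#\{u\in B(t): f(xug)\ne f(xu)\}\le|g|\cdot|\partial f\cap xB(t+|g|)|.\tag{2}$$
Indeed, let $g_i$ be the prefix of length $i$ of a fixed geodesic word for $g$. If $u$ is counted on the left, then $xug_i\in\partial f$ for some $0\le i<|g|$, and the pair $(i,xug_i)$ determines $u$.

**Definition.** A *configuration of size $M\ge1$* in a group $N$ consists of a function $f:N\to\{0,1\}$ and a set $U\subset N$ on which $f$ takes each value exactly $M$ times.

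A *letter* is a pair $e=(a,b)\in U^2$ with $f(a)\ne f(b)$. Its *value* is $\bar e=a^{-1}b$. There are $2M^2$ letters, and the *reversed* letter $(b,a)$ has value $\bar e^{\,-1}$. The value of a word $e_1\cdots e_n$ is $\bar e_1\cdots\bar e_n$.

For $j\geq1$, let $W_j$ be the set of products $uy$, where $u\in U$ and $y$ is the value of a word of length $j-1$. Thus $W_1=U$. The *crossing numbers* of the configuration are
$$k_j=\max_e\ \#\{x\in W_j: f(x\bar e)\ne f(x)\}.$$

**Lemma 2.** *Let $N$ be normal in $G$, and let $r\ge2$ be an integer with $\beta_N(r-2)\ge4v(2r)$. Then $N$ has a configuration with*
$$M\ge\tfrac14\beta_N(r-2),\qquad k_j\le2r\,v((2j+2)r)\quad(j\ge1).$$

*Proof.* Let $Y=N\cap B(r-2)$ and $m=|Y|$. Take $f$ from Lemma 1 with $D=r$. Call $x\in G$ *heavy* if $f=1$ on at least $m/2$ points of $xY$. Both heavy and non-heavy vertices exist, so some heavy vertex $x$ has a non-heavy neighbour $xs$. Translating $f$ on the left, we may assume $xs=1$.

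Then $f=0$ on more than $m/2$ points of $Y$. By (1) and (2), $f=1$ on at least $m/2-v(2r)\ge m/4$ points of
$$xYs=s^{-1}Ys\subset N\cap B(r).$$
So we can choose $U\subset N\cap B(r)$ such that $(f|_N,U)$ is a configuration of size $M=\lceil m/4\rceil$.

Since $f$ is not constant on $B(r)$, we have $d(1,\partial f)\le r$. Also $|\bar e|\le2r$ and $W_j\subset B((2j-1)r)$. The bound on $k_j$ follows from (2) and (1). ∎

## 3. Straight words

Fix a configuration $(f,U)$ of size $M$ in a group $N$. For $y\in N$, put
$$\Delta(y)=\{u\in U: f(uy)\ne f(u)\}.$$
Clearly $\Delta(1)=\varnothing$. For a letter $e=(a,b)$ we have $a\bar e=b$, and hence
$$a\in\Delta(\bar e),\qquad 1\le|\Delta(\bar e)|\le k_1.\tag{3}$$

Call a word $e_1\cdots e_n$ *straight* if
$$\Delta(\bar e_i\bar e_{i+1}\cdots\bar e_j)=\Delta(\bar e_i)\qquad\text{for all }1\le i\le j\le n.$$
Words of length at most one are straight, and so are consecutive subwords of straight words. By (3), a non-empty straight word has value different from $1$.

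Call a word $e_1\cdots e_j$ with $j\ge2$ *bad* if $e_1\cdots e_{j-1}$ is straight and
$$\Delta(\bar e_1\cdots\bar e_j)\ne\Delta(\bar e_1\cdots\bar e_{j-1}).$$
If $w$ is straight and $we$ is not, then $we$ has a bad suffix. In particular, every non-straight word has a bad subword.

**Lemma 3.**

(a) *For each $y\in N$, the set $\Lambda(y)$ of letters $e$ with $\Delta(\bar e)=\Delta(y)$ has at most $k_1M$ elements. A straight word $e_1\cdots e_n$ of value $y$ satisfies $e_i\in\Lambda\big((\bar e_1\cdots\bar e_{i-1})^{-1}y\big)$ for all $i$.*

(b) *For $n\ge1$, at most $k_1^nM^{n-1}$ straight words of length $n$ have any given value.*

(c) *Fix $j\ge2$ and a letter $e$. As $e_1\cdots e_{j-1}e$ ranges over the bad words of length $j$ ending in $e$, the product $\bar e_1\cdots\bar e_{j-1}$ takes at most $2Mk_j$ values.*

(d) *The number $b_j$ of bad words of length $j$ is at most $4k_jk_1^{j-1}M^{j+1}$.*

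*Proof.* (a) If $\Lambda(y)$ is non-empty, then $|\Delta(y)|\le k_1$ by (3). Every $(a,b)\in\Lambda(y)$ has $a\in\Delta(y)$, and for each $a$ there are at most $M$ choices of $b$. The second assertion is straightness applied to the suffix $e_i\cdots e_n$.

(b) Choose the letters from left to right. By (a), each of the first $n-1$ letters has at most $k_1M$ choices. The value $z$ of the last letter $(a,b)$ is then determined. By (3) there are at most $k_1$ choices of $a\in\Delta(z)$, and $b=az$.

(c) Let $y=\bar e_1\cdots\bar e_{j-1}$. Since $\Delta(y\bar e)\ne\Delta(y)$, some $u\in U$ satisfies $f(uy\bar e)\ne f(uy)$. So $x=uy$ is one of the at most $k_j$ points of $W_j$ with $f(x\bar e)\ne f(x)$. There are $2M$ choices of $u$, and $y=u^{-1}x$.

(d) Choose the last letter, then the value of the prefix, then the prefix. By (c) and (b),
$$b_j\le2M^2\cdot2Mk_j\cdot k_1^{j-1}M^{j-2}.\qquad∎$$

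## 4. Amenable groups

**Proposition 4.** *Suppose that a group $N$ has a configuration with*
$$M>4k_1\qquad\text{and}\qquad\sum_{j\ge2}k_j\Big(\frac{4k_1}{M}\Big)^{j-1}\le\frac1{16}.$$
*Then $N$ is not amenable.*

*Proof.* Suppose $N$ is amenable, and put $\lambda=M^2/4$.

*Step 1. There is a non-empty finite set $F\subset N$ such that, for each $x\in F$, at least $2\lambda$ letters $e$ satisfy $x\bar e\in F$.*

By Følner's criterion there is a non-empty finite set $F_0$ such that, for every letter $e$, more than half of the points $x\in F_0$ satisfy $x\bar e\in F_0$. So there are more than $M^2|F_0|$ pairs $(x,e)$ with $x,x\bar e\in F_0$.

Delete, one at a time, points $x$ for which fewer than $M^2/2$ letters $e$ have $x\bar e$ in the current set. By reversal of letters, as many pairs end at $x$ as start at $x$. Each deletion therefore destroys fewer than $M^2$ pairs. Hence the process stops at a non-empty set $F$.

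*Step 2. Many straight words stay in $F$.*

Fix $x_0\in F$. Let $c_n$ be the number of straight words $e_1\cdots e_n$ with $x_0\bar e_1\cdots\bar e_i\in F$ for all $i$, so $c_0=1$. We prove by induction that $c_{n+1}\ge\lambda c_n$.

The words counted by $c_n$ have at least $2\lambda c_n$ one-letter extensions that stay in $F$. A non-straight extension consists of a word counted by $c_{n+1-j}$ followed by a bad word of length $j$, for some $2\le j\le n+1$. The induction hypothesis gives $c_{n+1-j}\le\lambda^{1-j}c_n$. Therefore
$$c_{n+1}\ge2\lambda c_n-\sum_{j=2}^{n+1}b_jc_{n+1-j}\ge\lambda c_n\Big(2-\sum_{j\ge2}b_j\lambda^{-j}\Big).$$
By Lemma 3(d), $b_j\lambda^{-j}\le16k_j(4k_1/M)^{j-1}$. So the last sum is at most $1$, which completes the induction.

*Step 3.* Every word counted by $c_n$ has its value in $x_0^{-1}F$. By Step 2 and Lemma 3(b),
$$(M^2/4)^n\le c_n\le|F|\,(k_1M)^n\qquad\text{for all }n\ge1.$$
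Letting $n\to\infty$ gives $M\le4k_1$, a contradiction. ∎

**Proposition 5.** *Let $N$ be an amenable normal subgroup of $G$. Let $r\ge2$ be an integer and let $q\ge1$. If $v(jr)\le q^j$ for all integers $j\ge1$, then*
$$\beta_N(r-2)\le2^{11}r^2q^{10}.$$

*Proof.* Otherwise Lemma 2 applies and gives a configuration with $M>2^9r^2q^{10}$ and $k_j\le2rq^{2j+2}$. In particular $M>4k_1$. Put $\tau=8rq^6/M$, so that $\tau\le1/2$. Then
$$\sum_{j\ge2}k_j\Big(\frac{4k_1}M\Big)^{j-1}\le2rq^4\sum_{j\ge2}\tau^{j-1}\le4rq^4\tau=\frac{32r^2q^{10}}M<\frac1{16}.$$
This contradicts Proposition 4. ∎

**Proof of Theorem A.** (1) Let $\sigma>\omega(V_{\mathcal S})$. Then $v(t)\le e^{\sigma t}$ for all large $t$. So for all large $r$, Proposition 5 applies with $q=e^{\sigma r}$. It gives $\omega(\beta_N)\le10\sigma$.

(2) Suppose the upper limit is smaller than some $\theta<1/10$. Since $\beta$ is submultiplicative and unbounded, $v(t)\le\beta(t)^\theta$ for all large $t$. Hence, for all large $r$ and all $j\ge1$,
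$$v(jr)\le\beta(jr)^\theta\le\beta(r)^{\theta j}.$$
Proposition 5, with $N=G$ and $q=\beta(r)^\theta$, gives
$$\beta(r)\le\beta(2)\,\beta(r-2)\le2^{11}\beta(2)\,r^2\beta(r)^{10\theta}.$$
As $10\theta<1$, the group $G$ has polynomial growth. By Gromov's theorem [Gr] and the Bass–Guivarc'h formula [Gu1], $\beta(r)\asymp r^d$ for an integer $d$. We have $d\ge2$ because $G$ is not virtually cyclic. Then $V_{\mathcal S}(r)\gtrsim r^{d-1}$ by [BGT1, §3.2], so the upper limit is at least $1/2$. This is a contradiction. ∎

## 5. Groups satisfying a law

**Proposition 6.** *Suppose that $N$ satisfies a law given by a non-empty reduced word of length $\ell$. Then every configuration in $N$ satisfies $M\le5\ell^2k^3$, where $k=\max_{j\le3\ell}k_j$.*

*Proof.* Replace each variable $z$ of the law by a product $z_1z_2z_3$ of three new variables. This gives a law of length $3\ell$. Since the original word is reduced, any three consecutive symbols of the new law involve three different variables.

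Substitute independent, uniformly random letters for the variables, and the reversed letters for their inverses. The resulting word always has value $1$. It is therefore not straight, so it contains a bad subword.

Fix the position of a subword of length $j\ge2$, denote this subword by $e_1\cdots e_j$, and condition on $e_j$. We claim that for every $y\in N$,
$$\mathbb P\big(e_1\cdots e_{j-1}\text{ is straight with value }y\ \big|\ e_j\big)\le\frac{k_1^2}{2M^2}.\tag{4}$$

If $j\in\{2,3\}$, the letters $e_1,\dots,e_j$ are independent. Lemma 3(b) bounds the probability by $k_1/(2M^2)$ when $j=2$, and by $k_1^2/(4M^3)$ when $j=3$.

If $j\ge4$, reveal $e_1,e_2,e_3$ in order. They involve three different variables, at least two of which differ from the variable of $e_j$. So at least two of these letters are uniformly distributed given $e_j$ and the letters already revealed. By Lemma 3(a), each must fall in a set of at most $k_1M$ letters determined by $y$ and the earlier letters. The probability is thus at most $(k_1/2M)^2$. This proves (4).

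By Lemma 3(c) and (4), the subword is bad with probability at most $k_jk_1^2/M\le k^3/M$. There are fewer than $5\ell^2$ positions, so $1\le5\ell^2k^3/M$. ∎

**Proof of Theorem B.** Let $r\ge2$ be an integer. If $\beta_N(r-2)\ge4v(2r)$, then Lemma 2 and Proposition 6 give
$$\beta_N(r-2)\le160\,\ell^2r^3\,v((6\ell+2)r)^3.$$
If $\beta_N(r-2)<4v(2r)$, this inequality holds trivially. The theorem follows from the definition of $v$. ∎

## 6. Connected Lie groups

We use three known facts.

**(L1)** Every connected Lie group $G$ is quasi-isometric to a *triangulable* group $T$, that is, a closed connected group of real upper triangular matrices [Co, Lemma 6.7]. Such a group is simply connected.

**(L2)** The exponential radical $E$ of $T$ is the stable term of its lower central series. It is a closed, simply connected, nilpotent normal subgroup. There is $C$ such that $d_T(1,u)\le C\log(2+d_E(1,u))$ for all $u\in E$, where $d_E$ is the intrinsic Riemannian distance [Gu2, Os].

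**(L3)** We have $\operatorname{conedim}T=\dim T/E$ [Co, Theorem 1.1]. For a connected Lie group $G$, the number $\dim G/K$ is its asymptotic Assouad–Nagata dimension [HP], and so is a quasi-isometry invariant.

Thus $e(G)=\dim E$, and it suffices to prove Theorem C for a non-trivial triangulable group $T$.

### The case $\dim E\le1$

If $E$ is trivial, then $T$ is nilpotent and has polynomial growth. The kernel of a continuous epimorphism $T\to\mathbb R$ coarsely separates it.

Suppose the Lie algebra of $E$ is $\mathfrak e=\mathbb RX$. Since $[\mathfrak t,\mathfrak e]=\mathfrak e$, there is $Y\in\mathfrak t$ with $[Y,X]=X$. The operator $\operatorname{ad}Y$ is nilpotent on $\mathfrak t/\mathfrak e$, so its generalised kernel is a subalgebra complementary to $\mathfrak e$. Hence $T=E\rtimes H$ with $H$ nilpotent.

The retraction $T\to H$ is a continuous homomorphism, so it is $C'$-Lipschitz for some $C'$. Thus $H$ is undistorted and has polynomial growth as a subset of $T$.

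The complement of $H$ has the two components $\{\exp(tX)h:\pm t>0,\ h\in H\}$. If $d(\exp(tX),h)\le D$ with $h\in H$, applying the retraction gives $d(1,h)\le C'D$, and so $d(1,\exp(tX))\le(C'+1)D$. Therefore $d(\exp(tX),H)\to\infty$ as $t\to\pm\infty$, and $H$ coarsely separates $T$.

### The case $\dim E\ge2$

Let $m$ be a Haar measure on $E$. It is bi-invariant because $E$ is nilpotent. Let $\Omega(R)$ be the $d_E$-ball of radius $R$ about $1$. By [Gu1],
$$m(\Omega(R))\asymp R^\nu\quad(R\ge1),\qquad\text{with }\nu\ge\dim E\ge2.$$
Choose $\kappa\ge1$ such that, for every $s\in B_T(1,1)$, the automorphism $u\mapsto s^{-1}us$ of $E$ is $\kappa$-Lipschitz and multiplies measures of sets by at least $1/\kappa$. By (L2) there is $c>0$ such that, for all $R\ge2$,
$$\Omega(3\kappa R)\subset B_T(1,t),\qquad\text{where }t=c\log R.$$

Let $\mathcal S$ coarsely separate $T$ with constant $L$. Fix $R\ge2$, choose $S\in\mathcal S$ for the depth $t+L+1$, and let $f$ be the indicator function of one of the two components. If $d(p,p')\le1$ and $f(p)\ne f(p')$, then $d(p,S)<L+2$.

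*Step 1: the trace of the separator on a coset.* For $x\in T$, put
$$Z_x=\{u\in\Omega(3\kappa R): d(xu,S)<L+2\}.$$
The set $S\cap B_T(x,t+L+2)$ is covered by at most $V_{\mathcal S}(2t+2L+4)$ unit balls. The concentric balls of radius $L+3$ cover $xZ_x$. For each of them, the set of $u\in E$ with $xu$ in that ball lies in a left translate of the compact set $E\cap B_T(1,2L+6)$. Let $C_0$ be the measure of this compact set. Then, for every $x$,
$$m(Z_x)\le z:=C_0\,V_{\mathcal S}(2t+2L+4).\tag{5}$$

We shall show that $z\ge c'R^{\nu-1}$, with $c'>0$ independent of $R$. We may assume $z\le m(\Omega(R))/4$.

*Step 2: a ball in which both sides are large.* Call $x$ heavy if
$$m\{u\in\Omega(R):f(xu)=1\}\ge m(\Omega(R))/2.$$
By the choice of $S$, both heavy and non-heavy points exist. Subdividing a path between them, we find a heavy point $x$ and a non-heavy point $xs$ with $d(1,s)\le1$. Translating $S$ and $f$, we may assume $xs=1$.

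Let $\Omega_i=\{u\in\Omega(\kappa R):f(u)=i\}$. Since $1$ is not heavy, $m(\Omega_0)\ge m(\Omega(R))/2$. If $u\in\Omega(R)\setminus Z_x$ and $f(xu)=1$, then $s^{-1}us=xus\in\Omega_1$. Hence $m(\Omega_1)\ge m(\Omega(R))/(4\kappa)$.

*Step 3: averaging.* We follow the usual proof of the Poincaré inequality on a group. For $g\in\Omega(2\kappa R)$, subdivide a $d_E$-geodesic into steps of length at most one:
$$1=g_0,g_1,\dots,g_n=g,\qquad n\le3\kappa R.$$
If $u\in\Omega(\kappa R)$ and $f(ug)\ne f(u)$, then $ug_i\in Z_1$ for some $i<n$. By right-invariance and (5), the set of such $u$ has measure at most $3\kappa Rz$. Integrating over $g$ gives
$$m(\Omega_0)\,m(\Omega_1)\le m(\Omega(2\kappa R))\cdot3\kappa Rz.$$
Together with Step 2, this yields $z\ge c'R^{\nu-1}\ge c'R$.

We have proved that $V_{\mathcal S}(2c\log R+2L+4)\ge c'R/C_0$ for every real $R\ge2$. Hence $T\in\mathfrak M^+_{\exp}$, and Theorem C follows. ∎

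## 7. Property (T)

Let $G$ be infinite with property (T). For an orthogonal representation $(\mathcal H,\rho)$ of $G$, define
$$d:\mathcal H\to\mathcal H^\Sigma,\qquad(d\varphi)_s=\rho(s)\varphi-\varphi.$$
Each $\alpha\in\mathcal H^\Sigma$ extends uniquely to the free group on $\Sigma$ by the rule $\alpha_{ww'}=\alpha_w+\rho(w)\alpha_{w'}$. For a finite set $\mathcal R$ of relations of $G$, put $\delta\alpha=(\alpha_w)_{w\in\mathcal R}$. Then $\delta d=0$. We use this with $\mathcal H=\ell^2(G)$ and $\rho(g)\varphi(x)=\varphi(xg)$.

The following spectral gap is known; compare [Sh, BS]. We include the short proof.

**Lemma 7.** *There are a finite set $\mathcal R$ and $\eta>0$ such that $\|d^*\alpha\|^2+\|\delta\alpha\|^2\ge\eta\|\alpha\|^2$ for all $\alpha\in\ell^2(G)^\Sigma$.*

*Proof.* Otherwise there are unit vectors $\alpha^{(n)}$ such that $d^*\alpha^{(n)}\to0$ and $\alpha^{(n)}_w\to0$ for every relation $w$. In a Hilbert space ultrapower of $\ell^2(G)$, they define a $1$-cocycle $\alpha$ of $G$ with $\|\alpha\|=1$ and $d^*\alpha=0$.

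Property (T) implies that every $1$-cocycle in an orthogonal representation is a coboundary [BHV, Theorem 2.12.4]. So $\alpha=d\xi$ for some $\xi$, and $\|\alpha\|^2=\langle\xi,d^*\alpha\rangle=0$, a contradiction. ∎

**Proof of Theorem D.** For small $\varepsilon>0$, put
$$P=1-\varepsilon d^*d,\qquad Q=1-\varepsilon(dd^*+\delta^*\delta).$$
Then $P\varphi(x)=(1-2\varepsilon|\Sigma|)\varphi(x)+2\varepsilon\sum_s\varphi(xs)$ is a Markov operator. Both operators have $\ell^2$-norm at most some $\lambda\in(0,1)$. For $P$ this holds because $G$ is non-amenable, and for $Q$ it follows from Lemma 7.

There is an integer $p\ge1$ such that $Q\alpha(x)$ depends only on the restriction of $\alpha$ to $xB(p)$. So both operators act on arbitrary functions, and $dP=Qd$.

Fix $n\ge1$ and take $f$ from Lemma 1 with $D=n$. Put $f_i=P^if$ and $J=|\Sigma|\,v(2pn)$. Given $x\in G$, let $\alpha$ equal $df$ on $xB(pn)$ and $0$ elsewhere. By (1), $\|\alpha\|^2\le J$. For $0\le i\le n$, the function $df_i=Q^idf$ agrees with $Q^i\alpha$ on $xB(n-i)$. Thus
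$$\sum_{y\in xB(n-i)}|df_i(y)|^2\le\lambda^{2i}J.\tag{6}$$

For any function $\varphi$, the variance $P(\varphi^2)-(P\varphi)^2$ is pointwise at most $|d\varphi|^2$. The kernel $P^h(x,\cdot)$ is supported in $xB(h)$ and bounded by $\lambda^h$. Since $f^2=f$, telescoping and (6) give
$$f_n(x)-f_n(x)^2=\sum_{i=0}^{n-1}P^{n-1-i}\big(P(f_i^2)-(Pf_i)^2\big)(x)\le\sum_{i=0}^{n-1}\lambda^{n-1-i}\lambda^{2i}J\le n\lambda^{n-1}J.$$
By (6) with $i=n$, we also have $|df_n(x)|^2\le n\lambda^{n-1}J$.

Suppose that $n\lambda^{n-1}J<3/16$. Then $f_n$ takes no value in $[1/4,3/4]$, and it changes by less than $1/2$ along each edge. But $f_n$ takes the values $0$ and $1$ at the centres of the two balls of Lemma 1. This is impossible in a connected graph. Hence
$$v(2pn)\ge\frac{3}{16\,|\Sigma|\,n}\,\lambda^{1-n}\qquad\text{for all }n\ge1,$$
and $G\in\mathfrak M^+_{\exp}$. ∎
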